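\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cT}{\mathcal T}
\newcommand{\cP}{\mathcal P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cW}{\mathcal W_\epsilon}
\newcommand{\sB}{\mathsf B}
\newcommand{\sS}{\mathsf S}
\newcommand{\sY}{\mathsf Y}
\newcommand{\bz}{\mathbf z}
\newcommand{\by}{\mathbf y}
\newcommand{\fb}{\mathfrak b}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\dv}{\operatorname{div}}
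\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\title[The modulation approximation for unbounded times]{The Modulation Approximation to the 3D Water Wave Problem for $L^2$ Envelopes and Unbounded Times}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study wave packets of amplitude $\epsilon$ on a three dimensional fluid of infinite depth, under gravity and without surface tension. We justify the hyperbolic cubic nonlinear Schr\"odinger approximation for $L^2$ envelopes of any size, on every interval where the envelope has finite Strichartz norm. If the interval is infinite, the water wave is global and scatters. The approximation then holds for $t=o(\epsilon^{-3})$ and no longer, and it holds for all time once a linear phase is corrected. For $H^s$ envelopes, $0<s\le3$, we obtain the optimal rate $\epsilon^{s/3}$. For $H^2$ envelopes, a corrected approximation has error $O(\epsilon^2)$ uniformly in time. The proof uses normal forms, Strichartz estimates, and an energy estimate that follows the high frequency energy along slow curves.
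\end{abstract}

\maketitle

\section{Introduction}

Consider an ideal irrotational fluid that fills the region $\{z<h(t,x)\}$, $x\in\R^2$, and moves under unit gravity without surface tension. Let $\psi$ be the trace of the velocity potential on the surface, and let $G(h)$ be the Dirichlet--Neumann operator. The vertical and horizontal velocities at the surface are
\[
B=\frac{G(h)\psi+\nabla h\cdot\nabla\psi}{1+|\nabla h|^2},\qquad V=\nabla\psi-B\nabla h,
\]
and the motion is governed by \cite{Za,CS}
\begin{equation}\label{WW}
h_t=G(h)\psi,\qquad \psi_t=-h+\mathcal F,\qquad \mathcal F=\tfrac12(1+|\nabla h|^2)B^2-\tfrac12|\nabla\psi|^2 .
\end{equation}
With $\Lambda=|D|^{1/2}$, $u=h+i\Lambda\psi$ and $\cD=\partial_t+i\Lambda$, this becomes
\begin{equation}\label{WWu}
\cD u=\cN(u):=(G(h)-|D|)\psi+i\Lambda\mathcal F .
\end{equation}

We are interested in solutions close to a wave packet. After a scaling and a rotation the carrier wave vector is $e_1=(1,0)$, and the packet with envelope $A(T,X)$ is
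\[
\cW A(t,x)=\epsilon\, e^{i(x_1-t)}A\bigl(\epsilon^2t,\epsilon(x-\tfrac t2e_1)\bigr).
\]
The map $\cW$ preserves the norms of $L^\infty_tL^2_x$ and $L^3_tL^6_x$. It satisfies $\cD\cW A=\epsilon^2\cW(\partial_T+i\Omega^\epsilon(D))A$, where, for $\epsilon|\eta|\le\frac12$,
\begin{gather*}
\Omega^\epsilon(\eta):=\epsilon^{-2}\bigl(|e_1+\epsilon\eta|^{1/2}-1-\tfrac\epsilon2\eta_1\bigr)=\Omega_2(\eta)+\epsilon\Omega_3(\eta)+O(\epsilon^2|\eta|^4),\\
\Omega_2=-\tfrac18\eta_1^2+\tfrac14\eta_2^2,\qquad \Omega_3=\tfrac1{16}\eta_1^3-\tfrac38\eta_1\eta_2^2 .
\end{gather*}
Zakharov \cite{Za} found formally that the envelope obeys the hyperbolic cubic nonlinear Schr\"odinger equation (HNLS)
\begin{equation}\label{HNLS}
A_T+i\Omega_2(D)A=-\tfrac i2|A|^2A .
\end{equation}
A justification of this model has four steps:
\begin{itemize}
\item[(i)] solve \eqref{HNLS};
\item[(ii)] build from $A$ an approximate solution of \eqref{WWu};
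\item[(iii)] show that the water wave lives as long as the envelope does;
\item[(iv)] estimate the difference between the two.
\end{itemize}

Step (i) follows from Strichartz estimates, as for the elliptic equation \cite{GS}. Each $A(0)\in L^2$ has a maximal solution, which is locally in $L^3_TL^6_X$. This norm is finite on $[0,\infty)$ when it is small for the free evolution of $A(0)$. That covers all small data, and also data of arbitrarily large mass. On an interval where the norm is finite, $e^{iT\Omega_2(D)}A(T)$ has an $L^2$ limit at the right endpoint. If moreover $A(0)\in H^s$, then $A\in L^\infty H^s\cap L^3W^{s,6}$ and $|A|^2A\in L^1H^s$ on that interval.

Craig, Schanz and Sulem \cite{CSS} carried out Step (ii) in finite depth. Steps (iii) and (iv) are due to Totz \cite{To}, whose theorem is the only full justification in three dimensions that we know. It takes an envelope in $H^{s+13}$, $s\ge9$, with three derivatives in a weighted space, and data within $O(\epsilon^2)$ of a corrected packet. For finite $\mathscr T$ and any $\iota>0$ it gives an error $O(\epsilon^{2-\iota})$ on $[0,\mathscr T\epsilon^{-2}]$. For two dimensional fluids see \cite{TW,DSW,IT}; Ifrim and Tataru \cite{IT} treat $H^3$ envelopes on the same time scale.

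The global theory does not supply Step (iii). The results of Germain, Masmoudi and Shatah \cite{GMS}, Wu \cite{Wu} and Zheng \cite{Zh} need a small weighted norm. Zheng also proves almost global existence for small unweighted data. Recently Ifrim, Pineau and Tataru \cite{IPT} proved global existence, at low regularity, assuming only that the critical Besov norm is small. For a wave packet that norm is comparable to $\|A(0)\|_{L^2}$, however small $\epsilon$ is.

There are two difficulties in going beyond \cite{To}. First, the solution is not small in any Sobolev norm, so only its amplitude can serve as a small parameter. Second, quartic energy estimates ask for $u\in L^2_tL^\infty_x$, and this endpoint Strichartz bound fails in two horizontal dimensions. We replace it by a bound along curves. Energy at frequency $2^k$ travels with speed $O(2^{-k/2}+\|V\|_{L^\infty})$. The longer waves that act on it move much faster on average, and their amplitude is square integrable along every such slow curve.

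We now state the results. Let $\Pi$ be the Fourier projection onto $\{|\xi-e_1|\le\frac12\}$. Data $u_0=h_0+i\Lambda\psi_0$ always have $h_0,\psi_0\in H^\infty$, but only the displayed norms enter the estimates. The number $N_0$ is an absolute constant, and $N\ge N_0$ is an integer.

\begin{theorem}\label{Main}
Let $0<\mathscr T\le\infty$, and let $A\in C([0,\mathscr T),L^2)\cap L^3([0,\mathscr T),L^6)$ solve \eqref{HNLS}. Put $I_\epsilon=[0,\mathscr T\epsilon^{-2})$ and $A^\epsilon(T)=e^{-iT(\Omega^\epsilon-\Omega_2)(D)}A(T)$. There are $\epsilon_0,\delta_0,C>0$, depending on $A$ and $N$, such that the following hold whenever $0<\epsilon<\epsilon_0$ and
\[
\delta:=\|u_0-\Pi\cW A(0)\|_{H^{N+2}}\le\delta_0 .
\]
\begin{itemize}
\item[(a)] The solution of \eqref{WWu} exists on $I_\epsilon$, and $\|u\|_{L^\infty H^N\cap L^3L^6}\le C$ there. If $\mathscr T=\infty$, then $e^{it\Lambda}u(t)$ converges in $L^2$ as $t\to\infty$.
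\item[(b)] As $\epsilon\to0$,
\[
\sup_{t\in I_\epsilon}\|u(t)-\Pi\cW A^\epsilon(t)\|_{H^N}\le C\delta+o(1).
\]
The same holds with $A$ in place of $A^\epsilon$ on $I_\epsilon\cap[0,t_\epsilon]$, for any $t_\epsilon=o(\epsilon^{-3})$.
\item[(c)] If $A(0)\in H^s$ with $0<s\le3$, then for all $t\in I_\epsilon$,
\[
\|u(t)-\Pi\cW A(t)\|_{H^N}\le C_s\bigl(\delta+(\epsilon+\epsilon^3t)^{s/3}\bigr).
\]
\end{itemize}
\end{theorem}

The projection $\Pi$ may be dropped if the error is measured in $L^2$. The next result is the counterpart of the error bound in \cite{To}, with $\iota=0$, no weight, and no restriction on $\mathscr T$. It uses the quadratic normal form $\cQ$ of Lemma \ref{NF} and the resonant cubic term $\cZ$ of Section \ref{SecApprox}. We write $\Pi_\varrho$ for the projection onto $\{|\xi-e_1|\le\varrho\}$.

\begin{theorem}\label{Second}
Let $A$ be as in Theorem \ref{Main}, with $A(0)\in H^2$. There are $\varrho,\epsilon_0,\delta_0,C>0$ such that, for $0<\epsilon<\epsilon_0$, the narrow band Zakharov equation
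\[
\cD v=\Pi_\varrho\cZ(v),\qquad v(0)=\Pi_\varrho\cW A(0),
\]
has a solution on $I_\epsilon$, and $\|v-\cW A^\epsilon\|_{L^\infty L^2}=o(1)$. Let $\tilde u=v+\cQ(v,v)$. If $\delta:=\|u_0-\tilde u(0)\|_{H^{N+2}}\le\delta_0$, then $u$ exists on $I_\epsilon$ and
\[
\sup_{t\in I_\epsilon}\|u(t)-\tilde u(t)\|_{H^N}\le C(\delta+\epsilon^2).
\]
\end{theorem}

The time scale, the rate and the hypothesis of Theorem \ref{Main} are sharp.

\begin{proposition}\label{Sharp}
Take $u_0=\Pi\cW A(0)$.
\begin{itemize}
\item[(a)] If $\mathscr T=\infty$, $A\ne0$ and $\tau>0$, then $\|(u-\cW A)(\tau\epsilon^{-3})\|_{L^2}$ has a positive limit as $\epsilon\to0$.
\item[(b)] For $0<s\le3$ there is a family of data $A(0)$, depending on $\epsilon$ and bounded in $H^s$, for which $\|(u-\cW A)(\epsilon^{-2})\|_{L^2}\gtrsim\epsilon^{s/3}$.
\item[(c)] Suppose $A$ is only locally in $L^3L^6$ on $[0,\mathscr T)$. If the solutions $u$ exist on $I_\epsilon$ and are bounded in $L^3(I_\epsilon,L^6)$ as $\epsilon\to0$, then $A\in L^3([0,\mathscr T),L^6)$.
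\end{itemize}
\end{proposition}

\begin{remark}
One would like Theorem \ref{Main} with $\mathscr T=\infty$ for every $A(0)\in L^2$. By Proposition \ref{Sharp}(c), this is equivalent to a global $L^3L^6$ bound for every $L^2$ solution of \eqref{HNLS}. We do not prove that bound, and we know no proof of it. (Global existence of smooth solutions of \eqref{HNLS} is stated in \cite{To2}; we do not use it.) Also, we do not optimize $N_0$. Thus, although the envelope may be rough, perturbations of the data are measured in a higher norm than the lowest one allowed in \cite{To}. We work in Eulerian variables only.
\end{remark}

Several ideas are borrowed. Truncating the envelope, building an approximate solution by normal forms, and then shadowing it is the plan of \cite{IT}. Pairing Strichartz estimates that lose derivatives with a quartic energy estimate follows \cite{Zh}. The good unknown and its symmetrization come from \cite{La,AM,ABZ}, and the null structure of the quadratic terms from \cite{GMS}. Killip, Stovall and Visan \cite{KSV} embedded Schr\"odinger solutions, globally in time, in the semilinear Klein--Gordon flow. Our estimate along curves is related to Alinhac's ghost weight \cite{Al}, and it plays the role of the bilinear estimates in \cite{IT2,IPT}. The case $w=0$ of Theorem \ref{Stab} below is a smooth version of the global result of \cite{IPT}, and we claim no novelty for it.

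Section \ref{SecEq} collects the estimates for the equations. Section \ref{SecApprox} constructs the approximate solution. Section \ref{SecRem} proves a stability theorem whose constants do not depend on the length of the time interval. Section \ref{SecJust} deduces the results above.

\section{The Governing Equations}\label{SecEq}

\subsection{Notation and Local Theory}

We write $\|\cdot\|_q$ for the norm of $L^q(\R^2)$, and $f^+=f$, $f^-=\bar f$. The Littlewood--Paley projection $P_k$, $k\in\mathbb Z$, has a real radial symbol $\chi_k$ supported in $2^{k-1}\le|\xi|\le2^{k+1}$. For real $a$ we put $P_{\le a}=\sum_{k\le a}P_k$. When $k$ is fixed, $\tilde P=\sum_{|j-k|\le5}P_j$, with symbol $\tilde\chi$. The operator $\Op(p)$ is the usual left quantization of $p(x,\xi)$. Define
\begin{gather*}
\|f\|_{\sB^s_q}=\sum_{k\in\mathbb Z}(1+2^k)^s\|P_kf\|_q,\qquad
\|f\|_{\sS^s}=\|f\|_{L^3\sB^s_6}+\|f\|_{L^{5/2}\sB^s_{10}},\\
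\|f\|_{\sY^s}=\|f\|_{L^\infty H^s}+\|\cD f\|_{L^1H^s}.
\end{gather*}
We use Bernstein's inequalities freely. In particular $\|\Lambda f\|_{\sB^s_q}\lesssim\|f\|_{W^{s+1,q}}$, and $H^{s+2}\subset\sB^s_q$ for $q>2$.

Let $\phi(x)=\langle x\rangle^{-5/2}$. Then $\phi*\phi\lesssim\phi$ and $\phi(x+y)\lesssim\langle y\rangle^{5/2}\phi(x)$. A dyadic decomposition shows that
\begin{equation}\label{Kernel}
|\partial^\alpha n(\eta)|\lesssim|\eta|^{\frac12-|\alpha|}\langle\eta\rangle^{-3}\ \ (|\alpha|\le3)\qquad\Longrightarrow\qquad|n(D)f|\lesssim\phi*|f| .
\end{equation}

\begin{theorem}[{\cite[Theorem 1.2]{ABZ}, \cite[Theorem 1.4]{dP}}]\label{Cauchy}
Suppose $h_0,\psi_0\in H^\infty$ and the Taylor coefficient $1+(\partial_t+V\cdot\nabla)B$ initially has a positive lower bound. Then \eqref{WW} has a unique maximal solution in $C([0,t^*),H^\infty\times H^\infty)$. If $t^*<\infty$, then on $[0,t^*)$ either the Taylor coefficient has no positive lower bound, or $(h,\psi)$ is unbounded in $H^{10}\times H^{10}$.
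\end{theorem}

\subsection{Expansion of the Nonlinearity}

Flatten the domain by $z\mapsto z-h(x)$. The potential $\varphi$ then solves
\[
\dv_{x,z}(I+\mathbf m)\nabla_{x,z}\varphi=0\quad\text{in }z<0,\qquad
\mathbf m=\begin{pmatrix}0&-\nabla h\\-\nabla h^T&\nabla h\cdot\nabla h\end{pmatrix}.
\]
Let $Ef=\nabla_{x,z}e^{z|D|}\Lambda^{-1}f$; this is an isometry from $L^2(\R^2)$ into $L^2(\R^3_-)^3$. Let $\mathbb P$ be the orthogonal projection onto the closure of the gradients of test functions in $\R^3_-$. The variational formulation reads $(I+\mathbb P\mathbf m)\nabla\varphi=E\Lambda\psi$, so
\begin{equation}\label{DN}
G(h)=\Lambda E^*(I+\mathbf m)(I+\mathbb P\mathbf m)^{-1}E\Lambda .
\end{equation}
This defines $G(h)$ for complex $h$ with $\|\nabla h\|_\infty$ small. It also shows that $G=\sum G_n$, with $\|\Lambda^{-1}G_n(h)\Lambda^{-1}\|_{L^2\to L^2}\le(C\|\nabla h\|_\infty)^n$ and the corresponding multilinear bound. The terms obey the recursion of Craig and Sulem \cite{CS}: $G_0=|D|$ and
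\begin{equation}\label{Rec}
G_n=-\dv\frac{h^n}{n!}\nabla|D|^{n-1}-\sum_{j=1}^nG_{n-j}\frac{h^j}{j!}|D|^j .
\end{equation}
In particular $G_1=-\dv h\nabla-|D|h|D|$ and $G_2=-\frac12|D|\,[h,[h,|D|]]\,|D|$.

For $F=\cN$, $B$ or $V$, let $F_n$ be the symmetric real-multilinear form giving the term of degree $n$ in $u$. Call a form \emph{elementary} if it is built from finitely many products, conjugations, and Fourier multipliers that are smooth off the origin and homogeneous of degree at least $\frac12$. Elementary forms obey the Leibniz rule. Their output frequency is a signed sum of the input frequencies.

\begin{lemma}\label{Multi}
Let $F$ be $\Lambda^{-1}\cN$, $B$ or $V$. Every $F_n$ is elementary. There is an absolute integer $\ell\ge11$ such that
\begin{align}
\|F_n(f_1,\dots,f_n)\|_{W^{1,q}}&\lesssim\prod_j\|f_j\|_{W^{\ell-1,q_j}},&& n\le6,\quad \tfrac1q=\textstyle\sum_j\frac1{q_j}\le1,\label{Holder}\\
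\|F_n(f_1,\dots,f_n)\|_2&\le C^n\max_{i\ne j}\|f_i\|_{H^6}\|f_j\|_{H^6}\prod_{l\ne i,j}\|f_l\|_{W^{4,\infty}},&& n\ge2.\label{Tail}
\end{align}
\end{lemma}

\begin{proof}
By \eqref{Rec}, each term of $G_n$ begins and ends with $|D|$ or a derivative. Hence $\Lambda^{-1}G_n(h)\psi$ is elementary in $u$ for $n\geq1$. Each of $B_n,V_n,\mathcal F_n$ is a sum of at most $C^n$ products. Each product consists of components of $\nabla h$ and one or two factors $G_j(h)\psi$ or $\nabla\psi$. So these forms are elementary too. By \eqref{Kernel}, each multiplier involved satisfies $|n(D)f|\lesssim\phi*|\langle D\rangle^{2j}f|$ for some $j$, which gives \eqref{Holder}.

The Leibniz rule and \eqref{DN} give
\[
\|\Lambda^{-1}G_j(h_1,\dots,h_j)\psi\|_{H^3}\le C^{j+1}\|\Lambda\psi\|_{H^3}\prod_i\|h_i\|_{W^{4,\infty}} .
\]
Estimate one factor $G_j\psi$ or $\nabla\psi$ in $L^2$, and the other, if present, by $H^2\subset L^\infty$. This gives \eqref{Tail}.
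\end{proof}

Let $\lambda(x,\xi)=\bigl((1+\nabla h\cdot\nabla h)|\xi|^2-(\nabla h\cdot\xi)^2\bigr)^{1/2}$.

\begin{lemma}\label{Param}
If $h$ is complex and $\|\nabla h\|_{W^{2,\infty}}$ is small, then $\tilde P\bigl(G(h)\tilde P-\Op(\lambda\tilde\chi)\bigr)$ is bounded on $L^2$, uniformly in $k\ge0$. Its terms of degree at least three in $h$ sum to an operator of norm $O(\|\nabla h\|_{W^{2,\infty}}^3)$.
\end{lemma}

\begin{proof}
Let $\varsigma=(\lambda+i\nabla h\cdot\xi)/(1+\nabla h\cdot\nabla h)$. Then $\re\varsigma\ge|\xi|/2$, and $\varsigma$ is a root of the principal symbol of the flattened equation. Put $\varphi_0=\Op(e^{z\varsigma}\tilde\chi)\psi$. Its trace is $\tilde P\psi$ and its conormal derivative is $\Op(\lambda\tilde\chi)\psi$. By Schur's test, $f=\dv(I+\mathbf m)\nabla\varphi_0$ satisfies $\|f(z)\|_2\lesssim2^ke^{2^{k-9}z}\|\psi\|_2$.

Let $\varphi$ be the exact solution with the same trace. Hardy's inequality gives $\|\nabla(\varphi-\varphi_0)\|_{L^2}\lesssim\|zf\|_{L^2}\lesssim2^{-k/2}\|\psi\|_2$. For $\varphi'=e^{z|D|}\tilde P\psi'$, Green's formula gives
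\[
\int\bigl(G(h)\tilde P\psi-\Op(\lambda\tilde\chi)\psi\bigr)\tilde P\psi'
=\iint(I+\mathbf m)\nabla(\varphi-\varphi_0)\cdot\nabla\varphi'-\iint f\varphi' .
\]
Both terms are $O(\|\psi\|_2\|\psi'\|_2)$. The last assertion follows from Cauchy's estimates along complex multiples of $h$.
\end{proof}

\begin{lemma}\label{NF}
There is a symmetric real-bilinear form $\cQ$ such that
\begin{equation}\label{Homol}
\cD\cQ(f,g)=\cN_2(f,g)+\cQ(\cD f,g)+\cQ(f,\cD g).
\end{equation}
The form $P_k\cQ(P_{k_1}\cdot,P_{k_2}\cdot)$ has a kernel of $L^1$ norm $O(2^{(k+\max(k_1,k_2))/2})$. Consequently
\begin{equation}\label{QBound}
\|\cQ(f,g)\|_{\sB^s_q}\lesssim\|f\|_{\sB^{s+1}_{q_1}}\|g\|_{\sB^{s+1}_{q_2}},\qquad s\ge0,\quad \tfrac1q=\tfrac1{q_1}+\tfrac1{q_2}\le1 .
\end{equation}
\end{lemma}

\begin{proof}
Let $\xi=\xi_1+\xi_2$. Let $\mathfrak m$ and $\mathfrak M$ be the least and greatest of $|\xi|,|\xi_1|,|\xi_2|$. The symbols with which $\cN_2$ acts on $(f^\pm,g^\pm)$ are linear combinations of
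\[
\frac{\xi\cdot\xi_2-|\xi||\xi_2|}{|\xi_2|^{1/2}},\qquad\frac{\xi\cdot\xi_1-|\xi||\xi_1|}{|\xi_1|^{1/2}},\qquad|\xi|^{1/2}\,\frac{\xi_1\cdot\xi_2+|\xi_1||\xi_2|}{|\xi_1|^{1/2}|\xi_2|^{1/2}} .
\]
Each of the three numerators is $O(\mathfrak m^2)$ when the frequency missing from it is the smallest. Hence each symbol is $O((\mathfrak m|\xi|\mathfrak M)^{1/2})$.

Define $\cQ$ by dividing these symbols by $i\Phi$, where $\Phi=|\xi|^{1/2}\mp|\xi_1|^{1/2}\mp|\xi_2|^{1/2}$. Then \eqref{Homol} holds. For $0<a\le b$ we have $\sqrt a+\sqrt b-\sqrt{a+b}\ge(2-\sqrt2)\sqrt a$, so $|\Phi|\gtrsim\mathfrak m^{1/2}$. Take the smallest frequency and one other as coordinates. On a dyadic block, a derivative in the first costs at most $\mathfrak m^{-1}$ in these bounds, and a derivative in the second at most $\mathfrak M^{-1}$. This gives the kernel bound, and summation gives \eqref{QBound}.
\end{proof}

\subsection{Analytic Estimates}

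Given $M\ge1$, call a curve $\gamma$ \emph{$k$-slow} if
\[
|\gamma(t)-\gamma(t')|\le M\bigl(2^{-k/2}|t-t'|+|t-t'|^{2/3}\bigr).
\]

\begin{lemma}\label{Linear}
On any time interval, $\|f\|_{\sS^s}\lesssim\|f\|_{\sY^{s+1}}$. If $k$ is large in terms of $M$ and $\gamma$ is $k$-slow, then
\[
\|(P_{\le k/2}f)(t,\gamma(t))\|_{L^2_t}\lesssim_M\|f\|_{\sY^2}.
\]
If $\hat f$ is supported in $\{|\xi-e_1|\le\varrho\}$ with $\varrho\le\frac14$, the right side gains a factor $\varrho^{1/2}$.
\end{lemma}

\begin{proof}
By Duhamel's formula and Minkowski's inequality we may take $f=e^{-it\Lambda}f_0$. The Hessian of $|\xi|^{1/2}$ is nondegenerate, so $\|e^{-it\Lambda}P_j\|_{L^1\to L^\infty}\lesssim2^{3j/2}|t|^{-1}$. By \cite{KT}, $\|P_jf\|_{L^pL^q}\lesssim2^{3j/(2p)}\|P_jf_0\|_2$ when $\frac1p+\frac1q=\frac12$ and $p>2$. Summing in $j$ gives the first bound.

For the second, fix $j\le k/2$ and use the $TT^*$ argument. The kernel is
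\[
\int e^{i\xi\cdot(\gamma(t)-\gamma(t'))-i(t-t')|\xi|^{1/2}}\chi_j(\xi)^2\,d\xi=O(2^{2j}).
\]
If $|t-t'|\ge C_M2^{3j/2}$, then $|\gamma(t)-\gamma(t')|\ll2^{-j/2}|t-t'|$. The phase is then nonstationary, and the kernel is $O(2^{2j}\langle2^{j/2}(t-t')\rangle^{-2})$. Schur's test bounds the $j$th piece by $(2^{3j/4}+2^{7j/4})\|f_0\|_2$, and we may replace $f_0$ by its part at frequency about $2^j$. These bounds sum to $\|f_0\|_{H^2}$.

With a cutoff at scale $\varrho$ around $e_1$, the same argument bounds the kernel by $C_M\varrho^2\langle\varrho(t-t')\rangle^{-2}$. Its integral is $O(\varrho)$.
\end{proof}

The next lemma turns a bound along curves into a space-time bound.

\begin{lemma}\label{Transport}
Let $V$ be a real vector field and $\cT=V\cdot\nabla+\frac12\dv V$. Let $H(t)$ be self-adjoint, with kernel $K(t,x,y)$. Suppose that $b$ is continuous and
\[
\|V(t)\|_\infty+\sup_x\int|x-y|\langle x-y\rangle^3|K(t,x,y)|\,dy\le b(t).
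\]
Let $U\in C^1([0,t_1],H^\infty)$ solve $(\partial_t+\cT+iH)U=f$. There is an absolute $C_0$ with the following property. If $F\ge0$ satisfies $\int F(t,\gamma(t))\,dt\le\mu$ for all curves with $|\dot\gamma|\le C_0b$, then
\[
\|U\|_{L^\infty L^2}^2+\mu^{-1}\iint(\phi*F)|U|^2\lesssim\|U(0)\|_2^2+\iint|U||f| .
\]
\end{lemma}

\begin{proof}
The function $J(x,y)=2\im(\bar U(x)K(x,y)U(y))$ is antisymmetric, and
\[
\partial_t|U|^2+\dv(V|U|^2)=2\re(\bar Uf)+\int J(x,y)\,dy .
\]
Integration gives the bound in $L^\infty L^2$. Now let $\mathfrak e=\phi*|U|^2+\varepsilon\phi$, with $\varepsilon>0$. By antisymmetry, $\partial_t\mathfrak e+\dv\mathfrak j=\tilde f:=2\phi*\re(\bar Uf)$, where
\[
\mathfrak j(x')=\phi*(V|U|^2)(x')+\frac12\iint(x-y)J(x,y)\int_0^1\phi\bigl(x'-y+\vartheta(y-x)\bigr)\,d\vartheta\,dx\,dy .
\]
The inner integral is at most $C\langle x-y\rangle^{5/2}\min(\phi(x'-x),\phi(x'-y))$. Also $|J|\le|K|(|U(x)|^2+|U(y)|^2)$. Hence $|\mathfrak j|\le C_0b\,\mathfrak e$.

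Since $|\nabla\phi|\lesssim\phi$, the field $\mathfrak j/\mathfrak e$ is Lipschitz in space. Let $\gamma_y(t)$ be its flow, with Jacobian $\mathfrak J$. Then $\partial_t(\mathfrak e(t,\gamma_y)\mathfrak J)=\tilde f(t,\gamma_y)\mathfrak J$, and so
\[
\iint F\mathfrak e=\iint F(t,\gamma_y)\,\mathfrak e(t,\gamma_y)\mathfrak J\,dt\,dy\le\mu\int\sup_t\bigl(\mathfrak e(t,\gamma_y)\mathfrak J\bigr)\,dy\le\mu\bigl(\|\mathfrak e(0)\|_1+\|\tilde f\|_{L^1L^1}\bigr).
\]
Let $\varepsilon\to0$.
\end{proof}

\section{The Construction of the Approximate Solution}\label{SecApprox}

In this section $\hat v$ is supported in $\{|\xi-e_1|\le\varrho\}$, with $\varrho$ small. A form with $j_+$ factors $v$ and $j_-$ factors $\bar v$ has \emph{harmonic} $p=j_+-j_-$, and its output lies near the frequency $pe_1$. A superscript $p$ denotes the part of harmonic $p$.

Call a form \emph{regular} if, on such inputs, its kernel is a finite measure. Regular forms obey H\"older's inequality. The form $\cQ$ is regular on inputs near $e_1$. Applying an elementary form to regular forms gives a regular form.

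\subsection{The Correctors}

Define
\[
\Psi_2=\cQ(v,v),\qquad R_3=\cN_3(v,v,v)+2\cN_2(v,\Psi_2),\qquad\cZ(v)=R_3^1 .
\]
For $p\in\{-3,-1,3\}$, divide the symbol of $R^p_3$ by $i(|\xi|^{1/2}-\sum\pm|\xi_j|^{1/2})$, with the sign $+$ for factors $v$. This divisor is smooth and close to $i(|p|^{1/2}-p)\ne0$. The sum of the three resulting forms is a regular form $\Psi_3$, and
\[
\cD\Psi_3=R_3-\cZ+d\Psi_3(v)\cD v .
\]
Let $R_4$ be the quartic part of $\cN(v+\Psi_2+\Psi_3)-2\cQ(v,\cZ(v))$, and set
\[
\Psi_4=\sum_{p\in\{0,\pm2,\pm4\}}(i\Lambda-ip)^{-1}R_4^p .
\]
Since $d\Psi_4^p(v)(iv)=ip\Psi_4^p$, we have $\cD\Psi_4=R_4+d\Psi_4(v)(\partial_t+i)v$.

The harmonic $0$ needs some care. Write $\Psi_2^0=h^0+i\Lambda\psi^0$. Let $v$ have frequency $\xi_1$ and $\bar v$ frequency $\xi_2$, and put $\xi=\xi_1+\xi_2$ and $\varpi=|\xi_1|^{1/2}-|\xi_2|^{1/2}=O(|\xi|)$. At the level of symbols, \eqref{Homol} says
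\[
-i\varpi h^0-|\xi|\psi^0=\mathfrak g,\qquad h^0-i\varpi\psi^0=\mathfrak f .
\]
Here $\mathfrak g$ and $\mathfrak f$ are the zero harmonics of $G_1(h)\psi$ and $\mathcal F_2$. We have $\mathfrak g=\xi\cdot\mathfrak g'+|\xi|\mathfrak g''$, where $\mathfrak g',\mathfrak g'',\mathfrak f$ are smooth and $\mathfrak f=O(|\xi|^2)$. Therefore
\begin{equation}\label{Mean}
\psi^0=-\frac{\mathfrak g+i\varpi\mathfrak f}{|\xi|-\varpi^2}=-\frac{\mathfrak g}{|\xi|}+O(|\xi|),\qquad h^0=O(|\xi|).
\end{equation}
In these bounds each $\xi$-derivative costs at most $|\xi|^{-1}$. It follows that $\Lambda^{-1}\cQ^0$ is a sum of regular forms and Riesz transforms of regular forms. By Lemma \ref{Multi}, the same is true of $\Psi_4$. So $\Psi_4$ obeys H\"older's inequality with values in $L^2$.

\begin{lemma}\label{Cubic}
Polarize $\cZ$ so that it is linear and symmetric in $v_1,v_3$ and antilinear in $v_2$. If all $\hat v_j$ are supported in $\{|\xi-e_1|\le\varrho\}$, then
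\[
\|\cZ(v_1,v_2,v_3)+\tfrac i2v_1\bar v_2v_3\|_2\lesssim\varrho\prod_j\|v_j\|_6 .
\]
\end{lemma}

\begin{proof}
The symbol of $\cZ$ is smooth, except for terms in which a multiplier acts on a product of harmonic $0$, at frequency $\xi$ say. In $\cN_3$ that multiplier is $|D|$ or a derivative. In $\cN_2(v,\Psi_2^0)$ only $h^0$, $\nabla\psi^0$ and $|D|\psi^0$ occur. By \eqref{Mean}, all these terms have symbols $O(|\xi|)$. Summing over dyadic $|\xi|\lesssim\varrho$, their kernels have norm $O(\varrho)$. The smooth part differs from its value at the carrier frequency by a form with kernel of norm $O(\varrho)$.

To find that value, take $v=e^{i\vartheta}$ with $\vartheta=x_1-t$, so that $(h,\psi)=(\cos\vartheta,\sin\vartheta)$. Then $G_1(h)\psi=0$ and $\mathcal F_2=-\frac12\cos2\vartheta$. Hence $\Psi_2$ corresponds to $(\frac12\cos2\vartheta,\frac12\sin2\vartheta)$. At cubic order, the first harmonics are $\frac12\sin\vartheta$ from $G_1$, $\frac14\sin\vartheta$ from $G_2$, and $-\frac14\cos\vartheta$ from $\mathcal F$. The coefficient of $e^{i\vartheta}$ in $\frac34\sin\vartheta-\frac i4\cos\vartheta$ is $-\frac i2$.
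\end{proof}

\subsection{The Residual}

Put $\|f\|_*=\|f\|_{L^\infty L^2}+\|f\|_{\sS^0}+\|f\|_{L^2L^\infty}$.

\begin{proposition}\label{Residual}
Let $\|v\|_{\sY^0}\le M$ and $\nu=\|v\|_{L^\infty L^\infty}$, so that $\nu\lesssim\varrho M$. Let $w=v+\Psi_2+\Psi_3+\Psi_4$. If $\varrho$ is small in terms of $M$ and $N$, then $\hat w$ is supported in $\{|\xi|\le8\}$, and
\begin{gather*}
\|w-v\|_*\lesssim\nu^{1/2},\qquad\|\Psi_2\|_{L^\infty L^2\cap L^3L^6}\lesssim\nu,\qquad\|\Psi_3+\Psi_4\|_{L^\infty L^2\cap L^3L^6}\lesssim\nu^2,\\
\|\cD w-\cN(w)\|_{L^1H^{N+2}}\lesssim\|\cD v-\cZ(v)\|_{L^1L^2}+\nu^2+\nu\|(\Lambda-1)v\|_{L^3L^6}.
\end{gather*}
\end{proposition}

\begin{proof}
At each time, $\|\Psi_j\|_2\lesssim\|v\|_\infty^{j-1}$. Also $\|\Psi_2\|_{\sB^0_q}\lesssim\|v\|_\infty\|v\|_q$ and $\|\Psi_3\|_6\lesssim\|v\|_\infty^2\|v\|_6$. With Bernstein's inequality and Lemma \ref{Linear}, these give the first line.

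Let $e_v=\cD v-\cZ(v)$. By construction,
\[
\cD w-\cN(w)=e_v+2\cQ(v,e_v)+d\Psi_3(v)\cD v+d\Psi_4(v)\bigl(\cD v-i(\Lambda-1)v\bigr)-\cN_{\ge5},
\]
where $\cN_{\ge5}$ collects the terms of $\cN(w)$ of degree at least five in $v$. All terms except the last have bounded frequency, and H\"older's inequality bounds them as claimed. Finally $\|\cN_{\ge5}\|_{H^{N+2}}\lesssim\nu^2\|v\|_6^3$. To see this, use H\"older's inequality for $\cN_n(w)$ with $n\le6$. For $n\ge7$, use \eqref{Tail} and $\|v\|_\infty\lesssim\|v\|_6$.
\end{proof}

\section{The Remainder and Its Estimates}\label{SecRem}

\begin{theorem}\label{Stab}
Let $N\ge N_0$ and $M\ge1$. There are $c,C>0$ with the following property. Let $w=v+w'\in C(I,L^2)$, where $I=[0,t_*)$ and $t_*\le\infty$. Suppose that $\hat w$ is supported in $\{|\xi|\le8\}$, that $\hat v$ is supported in $\{|\xi-e_1|\le c\}$, and that
\[
\|v\|_{\sY^0}\le M,\qquad\|w'\|_*\le c,\qquad\delta:=\|u_0-w(0)\|_{H^{N+2}}+\|\cD w-\cN(w)\|_{L^1H^{N+2}}\le c .
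\]
Then $u$ exists on $I$, and $\|u-w\|_{L^\infty H^N\cap L^3L^6}\le C\delta$. If $t_*=\infty$, then $e^{it\Lambda}u(t)$ converges in $L^2$.
\end{theorem}

This section proves the theorem. Implicit constants depend only on $N$ and $M$. Put
\[
r=u-w,\qquad R=\cD w-\cN(w),\qquad N_1=N-6\ell,\qquad s_1=N_1-\ell,\qquad N_2=s_1-2 .
\]
We work on a compact interval $[0,t_1]$ on which $u$ exists, under the a priori assumption
\begin{equation}\label{Boot}
X:=\|r\|_{L^\infty H^N}+\|r\|_{L^3\sB^{N_1}_6}+\|r\|_{\sS^{N_2}}\le c^{1/2}.
\end{equation}
Define the following functions of time:
\[
\beta=\|w\|_{\sB_6^{N_1}}+\|r\|_{\sB_6^{N_1}},\qquad[r]=\|r\|_{\sB_6^{N_1}}+\beta\|r\|_{H^N},\qquad g=\beta^2[r]+\|R\|_{H^{N+2}} .
\]
By Lemma \ref{Linear} and Bernstein's inequality,
\[
\|\beta\|_{L^3}\lesssim1,\qquad\beta+\|w\|_{\sB^1_4}\lesssim c^{1/2},\qquad\|\beta\|_{L^p}\lesssim c^{1/8}\ \ (p\ge4),\qquad\|g\|_{L^1}\lesssim X+\delta .
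\]

\subsection{The Low Frequency Estimate}

Let $s\le s_1$. Suppose $f_2,\dots,f_n$ are $O(1)$ in $H^{s+\ell}$ and $O(\beta)$ in $\sB_6^{s+\ell}$. Write $[f]_s=\|f\|_{\sB_6^s}+\beta\|f\|_{H^s}$. The Leibniz rule, with \eqref{Holder} for $n\le4$ and \eqref{Tail} for $n\ge5$, gives
\begin{equation}\label{Diff}
\begin{aligned}
\|\cN_n(f,f_2,\dots,f_n)\|_{H^s}&\lesssim2^{-n}\beta^2[f]_{s+\ell},&&n\ge3,\\
\|\cN_n(f,f_2,\dots,f_n)\|_{\sB^s_3}&\lesssim2^{-n}\beta\,[f]_{s+\ell},&&n\ge2 .
\end{aligned}
\end{equation}
Let $y=r-\cQ(u+w,r)$. By \eqref{Homol},
\[
\cD y=\sum_{n\ge3}\bigl(\cN_n(u)-\cN_n(w)\bigr)-2\cQ(r,\cN(u))-2\cQ\bigl(w,\cN(u)-\cN(w)-R\bigr)-R .
\]
Now \eqref{Diff}, and \eqref{QBound} with exponents $(6,3)$, give
\begin{equation}\label{yBound}
\|y\|_{\sY^{s_1-1}}\lesssim\delta+\|g\|_{L^1}.
\end{equation}
Also by \eqref{QBound}, $\|\cQ(u+w,r)\|_2\lesssim c^{1/2}X$, and $\|\cQ(u+w,r)\|_{\sB_q^{N_2}}\lesssim\beta\|r\|_{\sB_6^{N_1}}$ for $q\ge6$. Hence
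\begin{equation}\label{Qr}
\|\cQ(u+w,r)\|_{L^\infty L^2\cap\sS^{N_2}\cap L^2\sB^{N_2}_\infty}\lesssim c^{1/8}X .
\end{equation}
With Lemma \ref{Linear} we conclude that
\begin{equation}\label{Low}
\|r\|_{L^\infty L^2}+\|r\|_{\sS^{N_2}}\lesssim\delta+\|g\|_{L^1}+c^{1/8}X .
\end{equation}
This estimate loses derivatives. The next four subsections recover them.

\begin{proposition}\label{High}
Under \eqref{Boot}, $\|r\|_{L^\infty H^N}\lesssim\delta+\|g\|_{L^1}+\|r\|_{L^\infty L^2}+X^2$.
\end{proposition}

\subsection{Linearization at a Fixed Frequency}

Fix $k\ge k_0$, where $k_0$ is large in terms of $N$ and $M$. Put
\[
u_\flat=P_{\le k/2}u,\qquad u_\sharp=u-u_\flat=(1-P_{\le k/2})r,\qquad\fb=\tilde P\cQ(u_\sharp,u_\sharp),\qquad\dot u=\tilde Pu-\fb .
\]
Say that a term has \emph{high degree} if its degree is at least $2^{k/2-10}$. Terms of lower degree in $u_\flat$ shift frequencies by at most $2^{k-9}$. In a sum over high degrees, the factor $2^{-n}$ in \eqref{Diff} beats any fixed power of $2^k$.

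In $\fb$, one input has frequency $\gtrsim2^k$ and the other has frequency $\gtrsim2^{k/2}$. Lemma \ref{NF} therefore gives
\begin{equation}\label{bBound}
\|\fb\|_2\lesssim2^{k-\frac32ks_1}\|r\|_{\sB_6^{N_1}}\|r\|_{H^N},\qquad\|\fb\|_3\lesssim2^{k-\frac32ks_1}\|r\|^2_{\sB_6^{N_1}} .
\end{equation}
We take $N_0$ so large that $\frac32s_1\ge N+\ell+4$.

\begin{lemma}\label{Lin}
We have $\cD\dot u=d\cN(u_\flat)\dot u+[\tilde P,d\cN(u_\flat)]u_\sharp+\mathcal E$, with $\|\mathcal E\|_2\lesssim2^{-(N+2)k}g$.
\end{lemma}

\begin{proof}
Write $\cN(u)=\cN(u_\flat)+d\cN(u_\flat)u_\sharp+\cN_2(u_\sharp,u_\sharp)+\mathcal R$. By \eqref{Homol},
\[
\mathcal E=\tilde P\cN(u_\flat)+\tilde P\mathcal R-2\tilde P\cQ\bigl(u_\sharp,(1-P_{\le k/2})\cN(u)\bigr)+d\cN(u_\flat)\fb .
\]
We estimate the four terms in order.

Since $\tilde P\cD w=0$, the first term is $\tilde P(\cN(u_\flat)-\cN(w))-\tilde PR$. Only high degrees contribute to the difference, and $u_\flat-w=P_{\le k/2}r$. So \eqref{Diff} gives the required bound.

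Each term of $\mathcal R$ has degree at least three and contains two factors $u_\sharp$. Apply $s_1$ derivatives, of which $j_1$ and $j_2$ fall on these two factors. In \eqref{Diff} with $s=0$, the two factors then gain $2^{-k(s_1-j_1)/2}2^{-k(s_1-j_2)/2}\le2^{-ks_1/2}$. Hence $\|\tilde P\mathcal R\|_2\lesssim2^{-\frac32ks_1}g$.

The third term is $O(2^{k-\frac32ks_1}g)$. This follows as for \eqref{bBound}, using $\|\cN(u)\|_{\sB_3^{s_1}}\lesssim\beta^2$.

For the fourth term use \eqref{bBound}. Its quadratic part is handled by \eqref{Holder} with exponents $(6,3)$, and the rest by \eqref{Diff}.
\end{proof}

From now on $B$, $V$, $G$ and $\lambda$ are evaluated at $u_\flat=h_\flat+i\Lambda\psi_\flat$. Put
\[
\dot u=\zeta+i\Lambda\dot\psi,\qquad\omega=\dot\psi-B\zeta,\qquad\bz=(\zeta,2^{k/2}\omega),\qquad a=1+\partial_tB+V\cdot\nabla B .
\]
By the shape derivative formula \cite[Chapter 3]{La}, the differential of $G(h)\psi$ in the direction $(\zeta,\dot\psi)$ is $G\omega-\dv(V\zeta)$. The differential of $\mathcal F$ is then
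\[
-V\cdot\nabla\dot\psi+BV\cdot\nabla\zeta+B\bigl(G\omega-\dv(V\zeta)\bigr).
\]
Let $f=[\tilde P,d\cN(u_\flat)]u_\sharp+\mathcal E$ and $\cT=V\cdot\nabla+\frac12\dv V$. Lemma \ref{Lin} becomes
\begin{equation}\label{System}
\begin{aligned}
(\partial_t+\cT)\zeta&=G\omega-\tfrac12(\dv V)\zeta+\re f,\\
(\partial_t+\cT)\omega&=-a\zeta+\tfrac12(\dv V)\omega+\Lambda^{-1}\im f-B\re f .
\end{aligned}
\end{equation}

\subsection{Symbols with Pointwise Bounds}

Let $m$ be a large even integer, and define
\[
\kappa(t)=\|\langle D\rangle^mu\|_\infty,\qquad\rho^2=\phi*|\langle D\rangle^mu|^2+\kappa^3 .
\]
Then $\rho\lesssim\kappa\lesssim\beta$, and
\begin{equation}\label{rho}
\rho(x)\lesssim\langle x-y\rangle^{5/4}\rho(y),\qquad\phi*\rho\lesssim\rho,\qquad\phi*\rho^2\lesssim\rho^2 .
\end{equation}
We write $f=O(\rho^j)$ if $|\partial_x^\alpha f|\lesssim\rho^j$. This bound, and the symbol bounds below, hold for derivatives up to an order that tends to infinity with $m$. The proof uses the symbolic calculus a fixed finite number of times, independently of $N$ and $k$. So $m$ can be fixed as an absolute constant. We then take $N_0$ large compared with $m$.

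Both $u$ and $u_\flat$ are $O(\rho)$. Suppose the inputs of a form $F_n$ of Lemma \ref{Multi} are $O(\rho)$ and have bounded Sobolev norms. For $2\le n\le4$ the output is $O(\rho^2)$, by \eqref{Kernel} and \eqref{rho}. For $n\ge5$ it is $O(C^n\kappa^{n-2})=O(2^{-n}\rho^2)$, by \eqref{Tail} and Sobolev embedding. Thus $\cN(u)$ and $\partial_t\cN(u)$ are $O(\rho^2)$. So are the nonlinear parts of $B$ and $V$, together with two time derivatives. It follows that
\begin{equation}\label{Coeff}
V=\nabla\psi_\flat+O(\rho^2),\qquad a=1-|D|h_\flat+O(\rho^2),\qquad\partial_ta=-|D|^2\psi_\flat+O(\rho^2).
\end{equation}
The same reasoning shows that the Taylor coefficient of $u$ itself is $1+O(\beta)$.

For $j=0,1,2$, let $S^d_j$ be the class of symbols with
\[
|\partial_x^\alpha\partial_\xi^{\alpha'}p|\lesssim\rho^j\,2^{k(d-|\alpha'|)}\langle2^{-k}\xi\rangle^{-l}
\]
for $\alpha,\alpha',l$ in the range just described. By \eqref{rho}, $\rho$ is an order function with uniform constants. So the semiclassical calculus \cite[Chapter 4]{Zw} applies, with parameter $2^{-k}$. Under composition the orders $d$ add, and so do the indices $j$, up to the value $2$. The symbol of a composition is the product of the symbols, modulo one order lower. The analogous statement holds for adjoints. One factor may also be a differential operator with coefficients $O(\rho^j)$. Finally,
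\begin{equation}\label{Pointwise}
|\Op(p)f|\lesssim2^{kd}\rho^j\cA|f|\quad\text{for }p\in S^d_j,\qquad\cA f:=2^{2k}\langle2^k\cdot\rangle^{-7}*f .
\end{equation}

We also need to keep track of the terms that are linear in $u_\flat$. Let $\cL^d$ consist of the symbols $\sum_\pm n_\pm(D_x,\xi)u_\flat^\pm$, where $n_\pm(\eta,\xi)$ is independent of $t$, is supported in $|\xi|\approx2^k$, and satisfies
\begin{equation}\label{Null}
|\partial_\eta^\alpha\partial_\xi^{\alpha'}n_\pm|\lesssim|\eta|^{1-|\alpha|}\langle\eta\rangle^C2^{k(d-|\alpha'|)},\qquad0<|\eta|\le2^{k/2+2},
\end{equation}
with $C$ absolute. By \eqref{Kernel}, $\cL^d\subset S_1^d$. This inclusion survives if $|\eta|^{1-|\alpha|}$ is weakened to $|\eta|^{\frac12-|\alpha|}$. Put $\Sigma^d=\cL^d+S_2^d$.

Let $p=p_0(\xi)+p_1$, with $p_0\in S_0^d$ supported in $|\xi|\approx2^k$ and $p_1\in\Sigma^d$. Let $p'$ be of the same kind with order $d'$, or let it be $a$ or $\dv V$ with $d'=0$. Then
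\begin{equation}\label{Calc}
\begin{gathered}
\Op(p)\Op(p')-\Op(pp')\in\Op\Sigma^{d+d'-1},\qquad\Op(p)^*-\Op(\bar p)\in\Op\Sigma^{d-1},\\
[\cT,\Op(p)]\in\Op\Sigma^d .
\end{gathered}
\end{equation}
Indeed, the terms with two powers of $\rho$ are covered by the calculus above, and the linear terms can be computed exactly. A multiplier $p_0(D)$ on the left multiplies $n_\pm$ by $p_0(\xi+\eta)$, and on the right by $p_0(\xi)$. Taking the adjoint replaces $n_\pm(\eta,\xi)$ by $\overline{n_\mp(-\eta,\xi+\eta)}$. The linear part of $V$ has only a factor $|\eta|^{1/2}$, but the commutator supplies a further factor $\eta$.

\subsection{The Normal Form Calculation}

Write $f_1\equiv f_2$ if
\[
f_1-f_2\in\Op(S_2^0)\bz+f',\qquad\|f'\|_2\lesssim\kappa^3\|\bz\|_2+2^{-(N+1)k}g .
\]
Let $H$ be the self-adjoint part of $\Op(\tilde\chi\sqrt{a\lambda})$, and let $\cP=\partial_t+\cT+iH$. By \eqref{Coeff} and \eqref{Calc}, $H=\Lambda\tilde P+H_1$ with $H_1\in\Op\Sigma^{1/2}$. Let $\chi'=\sum_{|j-k|\le3}\chi_j$. For $\theta\in\{\chi_k,\chi'\}$ define
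\begin{equation}\label{Zdef}
Z_\theta=\Op(\theta\sqrt a)\zeta+i\Op(\theta\sqrt\lambda)\omega\ \in\ \theta(D)(\zeta+i\Lambda\omega)+\Op(S^0_1)\bz .
\end{equation}

\begin{lemma}\label{Sym}
We have $\cP Z_\theta\equiv\Op(p_\theta)\bz$, where $p_\theta$ is a pair of symbols in $\cL^0$, supported in $\xi$ within $O(2^{k/2})$ of the support of $\theta$.
\end{lemma}

\begin{proof}
Insert \eqref{System}, and consider first the terms with $f$. The error $\mathcal E$ contributes $O(2^{-(N+\frac32)k}g)$ in $L^2$. Since $\tilde\chi=1$ within distance $2^{k-5}$ of the support of $\theta$, the commutator $[\tilde P,d\cN(u_\flat)]u_\sharp$ contributes only terms of high degree. This remains true after multiplication by $B$. For the same reason, $\theta(D)G(1-\tilde P)\omega$ consists of terms of high degree. By \eqref{Diff} and \eqref{DN}, all these terms are $\equiv0$.

Next we expand $G\tilde P$. The operator $G_1(h_\flat)\tilde P$ acts on $h_\flat$ with the symbol
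\[
-\tfrac12\bigl(|\eta|^2-(|\xi+\eta|-|\xi|)^2\bigr)\tilde\chi(\xi),
\]
so it lies in $\Op\cL^0$. In $G_2(h_\flat)\tilde P$ every factor $|D|$ acts at frequency $\approx2^k$, and $h_\flat=O(\rho)$. By the double commutator formula for $G_2$, its symbol is
\[
\frac{|\nabla h_\flat|^2|\xi|^2-(\nabla h_\flat\cdot\xi)^2}{2|\xi|}\,\tilde\chi\qquad\text{modulo }S_2^0 .
\]
This is the quadratic part of $\lambda\tilde\chi$. Lemma \ref{Param} handles the higher terms, with an error $O(\kappa^3\|\omega\|_2)$. Thus $\theta(D)G\omega\equiv\theta(D)\Op(\lambda\tilde\chi+p)\omega$ with $p\in\Sigma^0$.

By \eqref{Coeff}, $\partial_t(\theta\sqrt a)\in\Sigma^0$ and $\partial_t(\theta\sqrt\lambda)\in S_2^{1/2}$. Now \eqref{Calc} shows that
\[
(\partial_t+\cT)Z_\theta\equiv\Op(\theta\sqrt a\,\lambda)\omega-i\Op(\theta a\sqrt\lambda)\zeta\equiv-iHZ_\theta\qquad\text{modulo }\Op(\cL^0)\bz .
\]
Each linear term contains $\theta$ or a derivative of it, evaluated at $\xi$ or at $\xi+\eta$. This gives the claim about supports.
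\end{proof}

\begin{lemma}\label{GoodU}
There is a function $U\in P_k(\zeta+i\Lambda\omega)+\Op(S_1^0)\bz$ with $\cP U\equiv0$.
\end{lemma}

\begin{proof}
Let $Z=Z_{\chi'}$. The functions $\zeta,\omega$ are real, and $\chi'=1$ on the support of $p_{\chi_k}$. So \eqref{Zdef} and Lemma \ref{Sym} give
\[
\cP Z_{\chi_k}\equiv\sum_{\iota=\pm}\Op(p^\iota)Z^\iota,\qquad p^\iota=\sum_\pm n^\iota_\pm(D_x,\xi)u_\flat^\pm\in\cL^0 .
\]
Define $q^\iota$ by dividing $n^\iota_\pm$ by $i\Phi^\iota_\pm$, where
\[
\Phi^\iota_\pm=|\xi+\eta|^{1/2}\mp|\eta|^{1/2}-\iota|\xi|^{1/2}.
\]
We have $|\Phi^+_\pm|\approx|\eta|^{1/2}$ and $|\Phi^-_\pm|\approx2^{k/2}$, with matching bounds for the derivatives. The factor $|\eta|$ in \eqref{Null} therefore gives $q^+\in S_1^0$ and $q^-\in S_1^{-1/2}$.

Write $\bar H_1f=\overline{H_1\bar f}$, and let $\mathring q^\iota$ be $q^\iota$ with $u_\flat$ replaced by $P_{\le k/2}\cN(u)$. Then $\mathring q^\iota\in S_2^0$, because $\cN(u)=O(\rho^2)$. By the choice of $q^\iota$,
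\begin{align*}
\cP\Op(q^+)Z&=\Op(p^++\mathring q^+)Z+[\cT+iH_1,\Op(q^+)]Z+\Op(q^+)\cP Z,\\
\cP\Op(q^-)\bar Z&=\Op(p^-+\mathring q^-)\bar Z+[\cT,\Op(q^-)]\bar Z+i\bigl(H_1\Op(q^-)+\Op(q^-)\bar H_1\bigr)\bar Z+\Op(q^-)\overline{\cP Z}.
\end{align*}
The commutators lie in $\Op S_2^0$. So do the products with $H_1$, since $q^-$ has order $-\frac12$. By Lemma \ref{Sym}, the last term on each line is $\equiv0$. Hence $U=Z_{\chi_k}-\sum_\iota\Op(q^\iota)Z^\iota$ has the required properties.
\end{proof}

\subsection{The Energy Estimate}

\begin{proof}[Proof of Proposition \ref{High}]
Let $\mu>0$ be a small constant, to be fixed in terms of $N$ and $M$ before $c$ is chosen. We mark constants that depend on $\mu$. Put
\[
\tn{f}=\|f\|_{L^\infty L^2}+\mu^{-1/2}\|\rho f\|_{L^2L^2}.
\]
By \eqref{rho}, $\cA$ is bounded in this norm.

We apply Lemma \ref{Transport} to $U$, with $F=|\langle D\rangle^mu_\flat|^2$. The kernel of $H$ is $O(2^{5k/2}\langle2^k(x-y)\rangle^{-7})$, so we may take $b\approx2^{-k/2}+\beta$. Since $\|\beta\|_{L^3}\lesssim1$, the relevant curves are $k$-slow, with a constant depending only on $N$ and $M$. Decompose
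\[
u=v+w'+y+\cQ(u+w,r).
\]
Use Lemma \ref{Linear} for $v$, and Lemma \ref{Linear} with \eqref{yBound} for $y$. For the other two terms use the $L^2L^\infty$ bounds in $\|w'\|_*$ and \eqref{Qr}. This gives $\int F(t,\gamma(t))\,dt\lesssim c$. Moreover
\[
\int\kappa^3\,dt\lesssim c^{1/4}\|u\|_{\sS^{N_2}}^{5/2}\lesssim c^{1/4}.
\]
Both integrals are at most $\mu$ when $c$ is small.

The remaining part of $\rho^2$ is $F_\sharp=\phi*|\langle D\rangle^mu_\sharp|^2$. By \eqref{bBound}, $\|U\|_6\lesssim2^{-k(N_1-1)}[r]$. Hence, for $N_0$ large,
\[
\|F_\sharp U\|_2\le\|F_\sharp\|_3\|U\|_6\lesssim2^{-k(2N_1-m-1)}\beta^2[r]\le2^{-(N+1)k}g .
\]
Lemmas \ref{Transport} and \ref{GoodU}, with \eqref{Pointwise}, now give
\[
\tn U^2\lesssim\|U(0)\|_2^2+\mu\,\tn U\,\tn\bz+C_\mu2^{-(N+1)k}\|g\|_{L^1}\tn U .
\]
Since $\|U(0)\|_2\lesssim2^{k/2}\|\dot u(0)\|_2\lesssim2^{-(N+1)k}\delta$, we obtain
\begin{equation}\label{UBound}
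\tn U\lesssim\mu\tn\bz+C_\mu2^{-(N+1)k}(\delta+\|g\|_{L^1}).
\end{equation}

To compare different frequencies, put
\[
\by_j=\bigl(P_jh,\ 2^{j/2}(P_j\psi-B(u)P_jh)\bigr),
\]
where $B(u)$ is evaluated at the full solution. By Lemma \ref{Multi}, $\|B(u)-B\|_\infty\lesssim2^{-k}c^{1/2}$. Also $|[P_k,B]\zeta|\lesssim2^{-k}c^{1/2}\cA|\zeta|$. By \eqref{bBound}, $\tn\fb\le C_\mu2^{-(N+2)k}X^2$. By Lemma \ref{GoodU}, $\tn{P_k\bz}\lesssim\tn U+c^{1/2}\tn\bz$. Therefore
\begin{align*}
\tn\bz&\lesssim\sum_{|j-k|\le5}\tn{\by_j}+C_\mu2^{-(N+1)k}X^2,\\
\tn{\by_k}&\lesssim\tn U+c^{1/2}\tn\bz+C_\mu2^{-(N+1)k}X^2 .
\end{align*}
Combining these with \eqref{UBound}, we find for all $k\ge k_0$ that
\begin{equation}\label{Iter}
\tn{\by_k}\lesssim(\mu+c^{1/2})\sum_{|j-k|\le5}\tn{\by_j}+C_\mu2^{-(N+1)k}(\delta+\|g\|_{L^1}+X^2).
\end{equation}

For $k_0-5\le j<k_0$ we have $P_jw=0$. Hence $\|\by_j\|_2\lesssim\|r\|_2$ and $\|\rho^2\by_j\|_2\lesssim g$, which gives $\tn{\by_j}\le C_\mu(\|r\|_{L^\infty L^2}+\|g\|_{L^1})$. The quantity $\sup_{k\ge k_0}2^{(N+1)k}\tn{\by_k}$ is finite, since $u$ is smooth. Fix $\mu$, and then $c$, so small that the sum in \eqref{Iter} can be absorbed in this supremum. Then
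\[
\sup_{k\ge k_0}2^{(N+1)k}\tn{\by_k}\lesssim\delta+\|g\|_{L^1}+\|r\|_{L^\infty L^2}+X^2 .
\]
Finally $\|P_kr\|_2\lesssim2^{k/2}\|\by_k\|_2$ for $k\ge k_0$, and the proposition follows by summation.
\end{proof}

\subsection{Long-Time Existence}

\begin{proof}[Proof of Theorem \ref{Stab}]
We have $\|P_kr\|_{L^3L^6}\le\|P_kr\|_{L^{5/2}L^{10}}^{5/6}\|P_kr\|_{L^\infty L^2}^{1/6}$ and $\frac56N_2+\frac16N>N_1$. So the middle term of $X$ is bounded by the other two. For small $c$, \eqref{Low} and Proposition \ref{High} then give
\[
X(t)\le C'\Bigl(\delta+\int_0^t\beta^2[r]\,dt'\Bigr),\qquad t\le t_1,
\]
where $X(t)$ is the norm on $[0,t]$. Divide $[0,t_1]$ into $O(1)$ intervals $[\tau_j,\tau_{j+1}]$, on each of which $\|\beta\|_{L^3}$ is so small that $\int\beta^2[r]\le X(\tau_{j+1})/(2C')$. Then $X(\tau_{j+1})\lesssim\delta+X(\tau_j)$. Hence $X\le C\delta\le\frac12c^{1/2}$, which improves \eqref{Boot}.

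By continuity this bound holds as long as $u$ exists in $I$. The Taylor coefficient stays above $\frac12$, and $\|\psi\|_2$ grows at most linearly by \eqref{WW}. Theorem \ref{Cauchy} therefore shows that $u$ exists on all of $I$.

Let $t_*=\infty$. By \eqref{Homol}, \eqref{QBound} and \eqref{Diff}, $\|\cD(u-\cQ(u,u))\|_2\lesssim\beta^3$, which is integrable. The function $\|u(t)\|_6$ is Lipschitz and lies in $L^3$, so it tends to $0$. As $u$ is bounded in $H^N$, it follows that $\|\cQ(u,u)\|_2\lesssim\|u\|_{\sB^1_4}^2\to0$. Hence $e^{it\Lambda}u(t)$ converges in $L^2$.
\end{proof}

\section{Justification of HNLS}\label{SecJust}

Theorem \ref{Stab} and Proposition \ref{Residual} combine to give the following.

\begin{corollary}\label{Shadow}
Given $N\ge N_0$ and $M$, there are $\varrho_0,\delta_1>0$ with the following property. Let $\hat v$ be supported in $\{|\xi-e_1|\le\varrho_0\}$, with $\|v\|_{\sY^0}\le M$ on $I=[0,t_*)$. Put $\nu=\|v\|_{L^\infty L^\infty}$ and $\tilde u=v+\cQ(v,v)$. Suppose that
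\[
\delta':=\|u_0-\tilde u(0)\|_{H^{N+2}}+\|\cD v-\cZ(v)\|_{L^1L^2}+\nu^2+\nu\|(\Lambda-1)v\|_{L^3L^6}\le\delta_1 .
\]
Then $u$ exists on $I$, it scatters in $L^2$ if $t_*=\infty$, and $\|u-\tilde u\|_{L^\infty H^N\cap L^3L^6}\lesssim\delta'$. Moreover $\|\tilde u-v\|_{L^\infty H^{N+2}\cap L^3L^6}\lesssim\nu$.
\end{corollary}

Below, $M=\|A(0)\|_2+\|A\|_{L^3L^6}^3+1$ and $f_K=P_{\le\log_2K}f$. Note that $\|\epsilon^2\cW f\|_{L^1L^2}=\|f\|_{L^1L^2}$.

\subsection{Proof of Theorem \ref{Main}}

\begin{proof}[Proof of (a) and (b)]
Let $K=\epsilon^{-1/4}$ and $v^\circ=\cW A^\epsilon_K$. The Fourier support of $v^\circ$ has radius $O(\epsilon K)$, so $\nu\to0$. By \eqref{HNLS},
\[
(\partial_T+i\Omega^\epsilon(D))A^\epsilon_K=-\tfrac i2e^{-iT(\Omega^\epsilon-\Omega_2)(D)}(|A|^2A)_K .
\]
Thus $\|v^\circ\|_{\sY^0}\le M-1$. By dominated convergence, the right side tends to $-\frac i2|A|^2A$ in $L^1L^2$.

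We claim that $A^\epsilon_K\to A$ in $L^3([0,\mathscr T),L^6)$. We have
\[
A^\epsilon_K(T)=e^{-iT\Omega^\epsilon(D)}\Bigl(A(0)-\frac i2\int_0^Te^{iT'\Omega_2(D)}|A|^2A\,dT'\Bigr)_K .
\]
The Strichartz estimate for $e^{-iT\Omega^\epsilon(D)}f_K$ is uniform in $\epsilon$, by rescaling Lemma \ref{Linear}. By Minkowski's inequality and dominated convergence, it therefore suffices to show that
\[
e^{-iT\Omega^\epsilon(D)}f_K\to e^{-iT\Omega_2(D)}f\quad\text{in }L^3(\R,L^6)
\]
for each $f\in L^2$. By density we may take $\hat f\in C_c^\infty$. The convergence in $L^6$ is then locally uniform in $T$. Both sides are $O(|T|^{-2/3})$ in $L^6$, uniformly in $\epsilon$, by the dispersive estimate. This proves the claim.

The claim and Lemma \ref{Cubic} give $\|\cD v^\circ-\cZ(v^\circ)\|_{L^1L^2}\to0$. The set $\{e^{iT\Omega_2(D)}A(T)\}$ is precompact in $L^2$, so $\|A-A_K\|_{L^\infty L^2}\to0$. Corollary \ref{Shadow} therefore applies with $\delta'\le\delta+o(1)$. This gives (a) and the first part of (b).

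If $T\le\epsilon^2t_\epsilon$, then $T(\Omega^\epsilon-\Omega_2)(\eta)\to0$, uniformly in $T$ and locally uniformly in $\eta$. By the same precompactness, $A^\epsilon-A\to0$ in $L^2$ uniformly for such $T$. This gives the second part of (b).
\end{proof}

\begin{proof}[Proof of (c)]
Fix $t_1\in I_\epsilon$ and put $K=(\epsilon+\epsilon^3t_1)^{-1/3}$. If $K$ is bounded by a constant depending on $s$ and $A$, the estimate follows from (a). So assume $K$ is large, and take $v=\cW A_K$ on $[0,t_1]$.

Three errors make up $\|\cD v-\cZ(v)\|_{L^1L^2}$. The dispersive error is
\[
\|(\Omega^\epsilon-\Omega_2)(D)A_K\|_{L^1L^2}\lesssim\epsilon^3t_1K^{3-s}\|A\|_{L^\infty H^s}\lesssim K^{-s}.
\]
The truncation error is
\[
\|(|A|^2A)_K-|A_K|^2A_K\|_{L^1L^2}\lesssim K^{-s},
\]
because $A\in L^3W^{s,6}$ and $|A|^2A\in L^1H^s$. For the third error, decompose $A_K$ dyadically and apply Lemma \ref{Cubic} at the highest of the three frequencies. This gives
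\[
\|\cZ(v)+\tfrac i2|v|^2v\|_{L^1L^2}\lesssim\epsilon\sum_{1\le2^j\le K}2^{j(1-s)} .
\]
This is $O(\epsilon K)=O(\epsilon^{2/3})$ for all $s$, and $O(\epsilon)$ for $s>2$. In both cases it is $O(\epsilon^{s/3})=O(K^{-s})$. By Bernstein's inequality, $\nu=\epsilon\|A_K\|_{L^\infty L^\infty}$ obeys the same bounds.

Thus $\|v\|_{\sY^0}\le M$, and Corollary \ref{Shadow} applies with $\delta'\le\delta+O(K^{-s})$. Since $\|\Pi\cW A-v\|_{H^N}\lesssim K^{-s}$, the estimate follows at $t=t_1$.
\end{proof}

\subsection{The Second Order Approximation}

\begin{proof}[Proof of Theorem \ref{Second}]
Fix $\varrho=\varrho_0$ from Corollary \ref{Shadow}. The equation for $v$ is an ordinary differential equation in the range of $\Pi_\varrho$ in $L^2$. The function $v^\circ$ above solves it up to an error $o(1)$ in $L^1L^2$, and $v(0)-v^\circ(0)=o(1)$. Also
\[
\|\cZ(v)-\cZ(v^\circ)\|_2\lesssim(\|v\|_6+\|v^\circ\|_6)^2\|v-v^\circ\|_6 .
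\]
Divide $I_\epsilon$ into $O(1)$ intervals on which $\|v^\circ\|_{L^3L^6}$ is small, and apply Lemma \ref{Linear} on each. This shows that $v$ exists on $I_\epsilon$ and that $\|v-v^\circ\|_{\sY^0}=o(1)$. In particular $\|v\|_{\sY^0}\le M$.

Let $\mathcal J=\epsilon^{-1}(\nabla-ie_1)$. It commutes with $\cD$ and $\Pi_\varrho$. It obeys the Leibniz rule on $\cZ$, because $\cZ$ has harmonic $1$. Moreover $\|\mathcal J^\alpha v(0)\|_2\le\|A(0)\|_{H^2}$ for $|\alpha|\le2$. The same division of $I_\epsilon$, used first for $|\alpha|=1$ and then for $|\alpha|=2$, gives
\[
\|\mathcal J^\alpha v\|_{\sY^0}+\|\mathcal J^\alpha\cZ(v)\|_{L^1L^2}\lesssim1,\qquad|\alpha|\le2 .
\]
It follows that
\[
\|(1-\Pi_\varrho)\cZ(v)\|_{L^1L^2}\lesssim\epsilon^2,\qquad\|(\Lambda-1)v\|_{L^3L^6}\lesssim\|(\Lambda-1)v\|_{\sY^0}\lesssim\epsilon .
\]
Agmon's inequality $\|f\|_\infty^2\lesssim\|f\|_2\|\nabla^2f\|_2$, applied to $e^{-ix_1}v$, gives $\nu\lesssim\epsilon$. Corollary \ref{Shadow} now applies with $\delta'\le\delta+O(\epsilon^2)$.
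\end{proof}

\subsection{Sharpness}

\begin{proof}[Proof of Proposition \ref{Sharp}]
(a) Let $A_+=\lim_{T\to\infty}e^{iT\Omega_2(D)}A(T)$, which is nonzero by conservation of mass. At $T=\tau/\epsilon$ we have $T(\Omega^\epsilon-\Omega_2)\to\tau\Omega_3$ pointwise. By Theorem \ref{Main}(b), the limit in question is $\|(e^{-i\tau\Omega_3(D)}-1)A_+\|_2$, and this is positive.

(b) Let $K=\epsilon^{-1/3}$ and $A(0,X)=K^{1-s}f(KX)$, where $0\ne\hat f\in C_c^\infty$. These data are bounded in $H^s$ and have $L^2$ norm $K^{-s}\|f\|_2$. Hence $A=e^{-iT\Omega_2(D)}A(0)+O(K^{-3s})$ in $L^2$.

Apply Corollary \ref{Shadow} to $v=e^{-it\Lambda}u_0$. Here $\|\cZ(v)\|_{L^1L^2}\lesssim K^{-3s}$ and $\nu\lesssim\epsilon K^{1-s}$, so $\|u-v\|_{L^\infty L^2}=o(K^{-s})$. Since $(\Omega^\epsilon-\Omega_2)(K\eta)\to\Omega_3(\eta)$, the error at $t=\epsilon^{-2}$ is
\[
K^{-s}\bigl(\|(e^{-i\Omega_3(D)}-1)f\|_2+o(1)\bigr).
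\]

(c) Let $\mathscr T'<\mathscr T$. The proof of Theorem \ref{Main}(b) shows that the norm of $u$ in $L^3([0,\mathscr T'\epsilon^{-2}],L^6)$ tends to the norm of $A$ in $L^3([0,\mathscr T'],L^6)$. So the latter is bounded independently of $\mathscr T'$.
\end{proof}

\end{document}
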